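# Complete families of smooth space curves of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $c$ such that, for $d\ge 4g+c$, every complete family of smooth curves of degree $d$ and genus $g$ in complex projective 3-space is constant. This answers a question of Harris in all large degrees, for every genus. We also show that, when $g/d$ is bounded, the members of a nonconstant complete family lie on surfaces of bounded degree.

## 1. Introduction

We show here that a smooth space curve whose degree is large compared with its genus cannot move in a complete family without degenerating. Let $\mathcal H_{d,g}$ be the open subset of the Hilbert scheme that parametrizes smooth connected curves of degree $d$ and genus $g$ in $\mathbb P^3=\mathbb P^3_{\mathbb C}$.

**1.1 Theorem.** *There is a constant $c$ such that $\mathcal H_{d,g}$ contains no complete curve whenever $d\ge4g+c$.*

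Harris [H] asked whether smooth nondegenerate space curves can move in a complete family. Chang and Ran proved that rational and elliptic curves cannot [CR1], and that such a family has at most one effective parameter [CR2]. The first examples are due to Benoist [B]; among them is a family of curves of genus 2 and degree 5. He also showed that the base is never a rational curve. So the answer depends on $(d,g)$. As far as we know, no bound on $d$ was available for any $g\ge2$.

In lower degrees we obtain the following restriction.

**1.2 Theorem.** *Fix $a>0$. If $d$ is large enough and $g\le ad$, every member of a complete curve in $\mathcal H_{d,g}$ lies on a surface of degree at most $4+4a$. In particular, no member has maximal rank.*

We start from the Chern class formula which expresses that no member has a double point. Comparing it with the postulation of a plane section puts the curves of Theorem 1.1 on quartic surfaces. This part (§§2–3) is modelled on the work of Ellingsrud and Peskine on surfaces in $\mathbb P^4$ [EP].

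The new difficulty is that the quartics vary, are singular, and degenerate. We find that they move much more slowly than the curves (3.4). Intersection numbers on the family are then asymptotically those of a fixed quartic (5.1), and the contribution of the degenerate quartics can be bounded (6.2). This forces the whole family to lift to the minimal resolution. A second count of singular members shows that the resolution has Euler number $\le0$, and on such quartics $d\le4g$.

## 2. Notation and basic formulas

A *family* will mean a smooth surface $X\subset\mathbb P^3\times B$, where $B$ is a smooth connected projective curve, such that $X\to B$ is smooth with connected fibres $C_b$ of degree $d$ and genus $g$, not all equal. Every complete curve in $\mathcal H_{d,g}$ yields one.

Write $H$ for the plane class, $F$ for the class of a fibre and $\omega$ for the relative canonical class. Set
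$$\alpha=H^2,\qquad\beta=H\cdot\omega,\qquad\kappa=\omega^2 .$$
The curves sweep out a surface, so $\alpha>0$.

**2.1 Proposition** (double point formula, cf. [CR1]). *We have*
$$(2d-6)\alpha=4\beta+\kappa. \tag{1}$$

**Proof.** The normal bundle of $X$ is $N=T_{\mathbb P^3}|_X/\omega^{-1}$. Hence $c_1N=4H+\omega$ and $c_2N=6\alpha+4\beta+\kappa$. The class of $X$ in $\mathbb P^3\times B$ is $dH^2+\alpha HF$, so the self-intersection formula gives $c_2N=2d\alpha$. □

**2.2 Example.** If $g=1$, then $\omega$ is numerically trivial and (1) gives $d=3$. If $g=0$, then $\kappa=0$ and $(2H+d\omega)^2=0$, so $\beta<0$ and $d<3$. This recovers the result of [CR1] quoted above.

From now on $g\ge2$. Then $\omega$ is nef [A], so $\beta,\kappa\ge0$.

**2.3 Lemma.** *We have $d(d-3)\alpha\le2(d+g-1)\beta$.*

**Proof.** The class $(2g-2)H-d\omega$ is orthogonal to $F$. Its square is therefore $\le0$, by the Hodge index theorem. This gives $d\kappa\le4(g-1)\beta$. Substitute in (1). □

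**2.4 Remark.** By the minimal resolution of an integral surface $S$ we mean that of its normalization. We use the following standard fact. If $S$ is Gorenstein, the canonical class of the minimal resolution is the pullback of $\omega_S$ minus an effective divisor lying over $\operatorname{Sing}S$.

## 3. Plane sections

Let $\sigma$ be the least degree of a plane curve containing a general plane section of a general $C_b$. Then $\sigma(\sigma+1)/2\le d$. We need two classical results on integral space curves.

* The general plane section imposes independent conditions on forms of some degree $k\le d/\sigma+\sigma-2$. Indeed, its numerical character $n_0\ge\dots\ge n_{\sigma-1}$ has no gaps [GP1]. Hence $d=\sum(n_i-i)\ge\sigma(n_0-\sigma+1)$, and $k=n_0-1$ will do.
* If $d>\sigma^2+1$, the curve lies on a surface of degree $\sigma$ (Laudal [L], Gruson–Peskine [GP2]).

Fix a general plane $\Pi$ and put $\Gamma=X\cap(\Pi\times B)$. This is a smooth irreducible curve of degree $d$ over $B$. By adjunction, its ramification divisor over $B$ has degree $\alpha+\beta$.

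**3.1 Proposition.** *We have*
$$d(d-3)\le2(d+g-1)\left(2d/\sigma+2\sigma-5\right). \tag{2}$$

**Proof.** The direct image of $\mathcal O_\Gamma(k)$ on $B$ has degree $k\alpha-(\alpha+\beta)/2$. For $k$ as above it is generically generated by the forms of degree $k$, so this degree is $\ge0$. Thus $\beta\le(2k-1)\alpha$. Apply Lemma 2.3. □

**Proof of Theorem 1.2.** Put $\sigma_0=\lfloor4+4a\rfloor+1$ and suppose $\sigma\ge\sigma_0$. For large $d$ we have $\sigma<\sqrt{2d}\le d/\sigma_0$, hence $d/\sigma+\sigma\le d/\sigma_0+\sigma_0$. Now (2) yields
$$d-3\le4(1+a)(d/\sigma_0+\sigma_0),$$
which fails for large $d$.

So the general member lies on a surface of degree $s=\sigma_0-1$, and by semicontinuity every member does. Moreover $h^0(\mathcal O_{C_b}(s))\ge(s-a)d>\binom{s+3}3$ for large $d$. The restriction map in degree $s$ is thus neither injective nor surjective. □

For the rest of this section assume $d\ge4g+74$. If $\sigma\ge5$, then $d/\sigma+\sigma\le d/5+5$. The right side of (2) is then at most
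$$\tfrac12(5d-78)(2d/5+5)=d^2-\tfrac{31}{10}d-195,$$
a contradiction. Hence $\sigma\le4$.

Let $s\le4$ be the least degree of a surface containing a general $C_b$. That surface is integral, and it is unique by Bézout. We get a morphism $u:B\to|\mathcal O_{\mathbb P^3}(s)|$. Put $t=\deg u^*\mathcal O(1)\ge0$. Then $X$ lies on a hypersurface $\mathcal S\subset\mathbb P^3\times B$ of class $sH+tF$.

**3.2 Lemma.** *We have*
$$(2d-2s-1)\alpha-(2d+2g-2)t\ \le\ s\beta\ \le\ (2d+s^2-4s)\alpha-(d^2/s-sd)\,t .$$

**Proof.** The first inequality adapts [EP, Lemme 1]. Put $M=(s-1)H+tF$. The equation of $\mathcal S$ gives a section of $N^*(M+H)$. It is nonzero, because a general $C_b$ does not lie in the singular locus of its surface. Its zero scheme is cut out by the four partial derivatives, which are sections of $M$.

Let $Z$ be the divisorial part of this scheme and $W$ the residual finite scheme. Since $\mathcal I_W(M-Z)$ is globally generated, $\deg W\le(M-Z)^2$. Therefore
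$$c_2(N^*(M+H))=\deg W+Z\cdot(2M-2H-\omega)-Z^2\le M^2-Z\cdot(2H+\omega)\le M^2 .$$
The left side equals $2d\alpha-(M+H)(4H+\omega)+(M+H)^2$. Expanding gives the first inequality.

For the second, let $\Sigma$ be the minimal resolution of the integral surface $\mathcal S\cap(\Pi\times B)$. The curve $\Gamma$ is not in the singular locus, so it lifts isomorphically to $\Sigma$. There we have
$$H^2=t,\qquad H\cdot F=s,\qquad\Gamma\cdot H=\alpha,\qquad\Gamma\cdot F=d.$$
Adjunction and Remark 2.4 give $\alpha+\beta\le\Gamma^2+(s-3)\alpha+td$. The index theorem, applied to $s\Gamma-dH$, gives $s^2\Gamma^2\le2sd\alpha-d^2t$. Combine the two. □

**3.3 Remark.** Only the case $s=4$ is compatible with (1), since $\kappa\ge0$ gives $\beta\le(d-3)\alpha/2$. The next proposition makes this precise.

**3.4 Proposition.** *If $d\ge4g+74$, then $s=4$ and $t\le72\,\alpha/d^2$.*

**Proof.** By Lemma 3.2,
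$$(d^2/s-sd-2d-2g+2)\,t\le(s-1)^2\alpha\le 9\alpha.$$
The coefficient of $t$ is at least $d^2/4-13d/2\ge d^2/8$. This bounds $t$. If $s\le3$, the first inequality of the lemma now gives
$$2d-7-180/d\le3(d-3)/2,$$
which is false for $d\ge74$. □

## 4. Quartics

We write $e$ for the topological Euler number.

**4.1 Proposition.** *Let $S\subset\mathbb P^3$ be an integral quartic whose minimal resolution $\tilde S$ has $e(\tilde S)\le0$. Let $C\subset S$ be a smooth connected curve of degree $d$ and genus $g\ge2$, not contained in $\operatorname{Sing}S$. Then $d\le4g$.*

**Proof.** Identify $C$ with its strict transform, and write $K$ for the canonical class of $\tilde S$. By Remark 2.4, $-K$ is effective.

If $K$ were trivial, $\tilde S$ would be abelian, and $H^2=4$ would give $h^0(H)=2$, which is impossible. So $\tilde S$ is birationally ruled over a curve, of genus $\gamma\ge1$ because $e\le0$. Let $f$ be a fibre of the ruling and put $n=C\cdot f$.

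*Suppose $\gamma=1$.* Then $\tilde S$ is a $\mathbb P^1$-bundle and $K^2=0$. Write numerically
$$C=-\tfrac n2K+mf,\qquad H=-\tfrac{n'}2K+m'f,\qquad m,m'\in\tfrac12\mathbb Z .$$
From $H^2=2n'm'=4$ and $n'=H\cdot f\ge1$ we get $n'\le4$ and $m'\le2$. Adjunction gives $g-1=m(n-1)$, so $\frac12\le m\le g-1$. Hence
$$d=n'm+m'n\le4m+2+2(g-1)/m .$$
The right side is convex in $m$ and equals $4g$ at both ends of the interval.

*Suppose $\gamma\ge2$.* Then $K^2\le-8$ and $K\cdot H\le0$, so $(K+H)^2<0$ and $K+H$ is not nef. By the cone theorem it is negative on a $K$-negative extremal curve. This is not a $(-1)$-curve, since by minimality those have positive degree. Thus $\tilde S$ is a $\mathbb P^1$-bundle with $H\cdot f=1$.

As $-K$ is effective with negative square, there is a section $D$ with $D^2=-r<0$. Intersecting $-K$ with the nef class $D+rf$ gives $r\ge2\gamma-2\ge2$. Now $4=H^2=r+2H\cdot D$, and $H\cdot D\neq1$ because $D$ is not rational. So $H\cdot D=0$ and $r=4$; that is, $S$ is a cone.

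Since $C$ is smooth in $\mathbb P^3$, we have $C\cdot D\le1$. Hence $d=4n+C\cdot D\le4n+1$. Finally $n\le g-1$ by the Hurwitz formula. □

## 5. Sequences of families

Suppose Theorem 1.1 is false. Then there are families $X_\nu\to B_\nu$ with $d_\nu\ge4g_\nu+\nu$ for all $\nu\ge74$. By Proposition 3.4 they lie on quartics, and
$$d_\nu\to\infty,\qquad t_\nu d_\nu/\alpha_\nu\to0 . \tag{3}$$
We pass to subsequences freely. Constants implied by $O(\ )$ do not depend on $\nu$.

Let $T\subset|\mathcal O_{\mathbb P^3}(4)|$ be minimal among the closed sets containing $u_\nu(B_\nu)$ for infinitely many $\nu$, and keep only those $\nu$. Then $T$ is irreducible, and each proper closed subset of $T$ contains only finitely many of the $u_\nu(B_\nu)$.

We may *alter* $T$. This means replacing it by a projective variety that is generically finite over it, and each $B_\nu$ by a finite cover to which $u_\nu$ lifts. Both $\alpha_\nu$ and $t_\nu$ are multiplied by the degree of the cover, so the properties above persist. The pullback of $\mathcal O(1)$ remains big. Consequently any fixed line bundle on $T$ has degree $O(t_\nu)$ on $B_\nu$.

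A *model* is an integral projective variety $Y$ with a birational morphism to the universal quartic over $T$. We write $Y_\eta$ for its geometric generic fibre. When $T$ is altered, $Y$ is replaced by the main component of its pullback.

A proper closed subset of $Y$ has general fibres of dimension $\le1$ and bounded degree. Since $d_\nu\to\infty$, for large $\nu$ we get rational maps $X_\nu\dashrightarrow Y$ whose images are not contained in that subset. Let $X'_\nu\to X_\nu$ resolve these maps. Intersection numbers on $X'_\nu$ of classes from $Y$ do not depend on the resolution.

The proof of the next result follows the usual comparison of heights attached to divisors of equal degree on a curve.

**5.1 Proposition.** *For line bundles $D,D'$ on a model $Y$,*
$$\lim_\nu\frac{D\cdot D'\cdot X'_\nu}{\alpha_\nu}=\frac{D\cdot D'\cdot Y_\eta}4 .$$
*The same holds with $D\cdot D'$ replaced by $c_2$ of a vector bundle of rank 2.*

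**Proof.** Let $|P|$ be either the system of planes or a very ample system on $Y$. We claim that
$$P\cdot D\cdot Y_\eta>0\quad\Longrightarrow\quad P\cdot D\cdot X'_\nu\ge-O(t_\nu d_\nu). \tag{4}$$

Consider the universal member of $|P|$ as a scheme over $T\times|P|$. By Bertini, its generic fibre is an irreducible curve, and $D$ is ample on it. So there are an integer $m>0$, an ample bundle $L$ on $T\times|P|$ and a dense open $V\subset T\times|P|$ such that $mD+L$ has no base point over $V$.

For large $\nu$ and general $\lambda\in|P|$, the generic point of $B_\nu\times\{\lambda\}$ maps into $V$. The member $\lambda$ cuts on $X'_\nu$ an irreducible curve which dominates $B_\nu$, and $mD+L$ has degree $\ge0$ on that curve. The degree of the curve over $B_\nu$ is $O(d_\nu)$, because $kH-P$ is effective on $Y_\eta$ for some $k$. So $L$ has degree $O(t_\nu d_\nu)$ on it. This proves (4).

Apply (4) with $P=H$ to the classes $\pm(D'-rH)$, for rational $r$ on either side of $H\cdot D'\cdot Y_\eta/4$. In view of (3), this proves the assertion for the pair $(H,D')$.

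Next let $P$ be very ample. Apply (4) to $\pm(D'-rH)$, with $r$ on either side of $(P\cdot D'\cdot Y_\eta)/(P\cdot H\cdot Y_\eta)$, and use the case $(H,P)$. This proves the assertion for $(P,D')$. The general case follows by linearity.

Finally, a bundle of rank 2 becomes an extension of line bundles on some model dominating $Y$. □

We say that the sequence *lifts* to $Y$ if the maps $X_\nu\dashrightarrow Y$ are morphisms. In that case $X_\nu\to Y\times_TB_\nu$ is a closed embedding, since $X_\nu\to\mathbb P^3\times B_\nu$ is one. Lifting is preserved when $T$ is altered. It is also preserved when $Y$ is normalized, because $X_\nu$ is normal.

**5.2 Corollary.** *Suppose the sequence lifts to $Y$. Let $W\subset Y$ be a closed subscheme which maps into a section of $\mathbb P^3\times T\to T$, and let $\mathcal E$ be the exceptional divisor of the blowup $Y'$ of $W$. Suppose $W$ cuts on $X_\nu$ a finite scheme, of length $n_\nu$. Then this scheme is curvilinear, and*
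$$\lim n_\nu/\alpha_\nu=-\tfrac14\,\mathcal E^2\cdot Y'_\eta .$$

**Proof.** The finite scheme lies in a section of $\mathbb P^3\times B_\nu\to B_\nu$. It is therefore curvilinear, hence a local complete intersection in $X_\nu$. So its length equals its multiplicity, which is $-\mathcal E^2\cdot X'_\nu$. Apply Proposition 5.1 to $Y'$. □

## 6. Singular points

In the next two lemmas $Y_\eta$ is normal, and $p:T\to Y$ is a section which gives a singular point of $Y_\eta$. After altering $T$, we may choose an effective Cartier divisor $\Delta\subset T$ whose complement $U$ has the following properties.

* A neighbourhood of $p(U)$ is flat over $U$, and smooth over $U$ away from $p(U)$.
* This neighbourhood has a resolution which is smooth over $U$, is an isomorphism away from $p(U)$, and induces the minimal resolution of each fibre.
* The exceptional locus is a union of relative Cartier divisors with integral fibres.

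Put $R=\mathbb C[[\pi]]$ and $\mathbb D=\operatorname{Spec}R[[x]]$. The first lemma says that, over $U$, a smooth arc through $p$ is not a limit of arcs missing $p$. For a constant family this also follows from the Ramanujam–Samuel theorem. A related Euler characteristic argument for families of arcs appears in [FP].

**6.1 Lemma.** *Let $\operatorname{Spec}R\to U$ be a morphism. There is no $R$-morphism $\mathbb D\to Y_R$ which is an immersion on the closed fibre and for which the inverse image of $p$ is supported exactly at the closed point.*

**Proof.** Such a morphism embeds $\mathbb D$ in the completion of $Y_R$ at the closed point of $p$. Let $\mathcal C$ be its strict transform in the resolution; it is a Cartier divisor. The closed fibre of $\mathcal C$ is $\mathcal C_0=C'+\Theta$, where $C'$ maps isomorphically to $\mathbb D_0$ and $\Theta\ge0$ is exceptional.

Over the generic point of $R$, the divisor $\mathcal C$ misses the exceptional locus. Hence $\mathcal C_0\cdot E=0$ for every exceptional curve $E$. Since $C'$ meets some $E$, we have $\Theta\ne0$. Also $C'\cdot\Theta=-\Theta^2$. Minimality gives $K\cdot\Theta\ge0$, so
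$$\chi(\mathcal O_\Theta(-C'))=\tfrac12(\Theta^2-K\cdot\Theta)<0 .$$

On the other hand, $\rho:\mathcal C\to\mathbb D$ is proper, and is an isomorphism off the closed point. The cone of $\mathcal O_{\mathbb D}\to\mathbf R\rho_*\mathcal O_{\mathcal C}$ thus has cohomology of finite length. So its derived restriction to $\pi=0$ has Euler characteristic zero. That restriction is the cone of $\mathcal O_{\mathbb D_0}\to\mathbf R\rho_*\mathcal O_{\mathcal C_0}$. The exact sequence
$$0\to\mathcal O_\Theta(-C')\to\mathcal O_{\mathcal C_0}\to\mathcal O_{C'}\to0$$
now gives $\chi(\mathcal O_\Theta(-C'))=0$, a contradiction. □

To control what happens over $\Delta$ we use Elkik's lemma [E, Lemme 1]. For an ideal $J\subset A[z_1,\dots,z_N]$, let $\mathcal J$ be its Jacobian ideal in the sense of [E]. It defines the locus where $V(J)$ is not smooth over $A$, and its image under a base change lies in the new Jacobian ideal. The lemma reads as follows.

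> Let $A$ be noetherian and complete with respect to a nonzerodivisor $y$. Suppose $z\in A^N$ satisfies $y^h\in\mathcal J(z)$ and $J(z)\subset(y^j)$, with $j>2h$. Then there is $z'\equiv z \pmod{y^{j-h}}$ with $J(z')=0$.

**6.2 Lemma.** *Suppose the sequence lifts to $Y$, and $p(T)$ cuts on $X_\nu$ a finite scheme of length $n_\nu$. Then $n_\nu=O(t_\nu)$.*

**Proof.** Cover $T$ by finitely many affine open sets $T_0$ with the following properties: $\Delta$ has an equation $\theta$ on $T_0$, and a neighbourhood of $p(T_0)$ has the form $V(J)\subset\mathbb A^N\times T_0$, with $p$ the zero section. Put $\mathfrak m=(z_1,\dots,z_N)$. Over $T_0\cap U$ there are an integer $h$ and an element $v\in1+\mathfrak m$ with
$$v\,\mathfrak m^h\subset\mathcal J+J. \tag{5}$$

Set $j=2h+2$. Let $Q$ be the affine scheme of finite type parametrizing pairs $(w,z)$, where $w\in T_0$ and $z$ is an $N$-tuple of polynomials in $x$ of degree $<j$ such that
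$$z_1=x,\qquad J_w(z)\equiv0 \pmod{x^j}.$$
Let $Q^0\subset Q$ be defined by $z(0)=0$, and let $Q^1$ be the closure of its complement.

We claim that $Q^0$ and $Q^1$ do not meet over $U$. Otherwise there is an $R$-point $(w,z)$ of $Q$ over $U$ for which $z(0)$ has finite order $n\ge1$ in $\pi$. The entries of $z$ generate the ideal $\mathfrak n=(x,\pi^n)$ of $R[[x]]$. By (5) and Nakayama's lemma, $\mathfrak n^h\subset\mathcal J(z)$.

Apply Elkik's lemma in $R[[x]]/(\pi^{nj})$ with $y=x$, and lift the solution to $R[[x]]$. We obtain $z'\equiv z\pmod{\mathfrak n^2}$ with $J(z')\subset(\pi^{nj})$. As before, $\mathfrak n^h\subset\mathcal J(z')$. Apply the lemma again, in $R[[x]]$ with $y=\pi^n$. We obtain an exact solution $z''\equiv z\pmod{\mathfrak n^2}$. Its entries still generate $\mathfrak n$, so it contradicts Lemma 6.1. This proves the claim.

By the Nullstellensatz, some power $\theta^k$ lies in the sum of the ideals of $Q^0$ and $Q^1$. Take one $k$ that works for all charts and all choices of the distinguished coordinate $z_1$.

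Now let $X_\nu$ meet $p$ over a point $b\in B_\nu$. Some coordinate, say $z_1=x$, is a local parameter on $C_b$ at the point of intersection. The completed local ring of $X_\nu$ there is $R[[x]]$. Truncating the coordinates gives an $R$-point of $Q$, which lies in $Q^1$ because the intersection is finite. Hence the local length of the intersection is
$$\operatorname{ord}z(0)\le k\operatorname{ord}_b\theta .$$
Summing over $b$ gives $n_\nu\le k\deg u_\nu^*\Delta=O(t_\nu)$. □

**6.3 Proposition.** *After altering $T$, the sequence lifts to a model $Y$ such that $Y_\eta$ is the minimal resolution of the generic quartic.*

**Proof.** Start with the normalization of the universal quartic. Suppose the sequence lifts to a model $Y$ with $Y_\eta$ normal and singular. After altering $T$, a chosen singular point extends to a section $p$.

If $p$ cut a finite scheme on infinitely many $X_\nu$, Corollary 5.2 would give $n_\nu/\alpha_\nu\to\frac14\operatorname{mult}_pY_\eta>0$ along those $\nu$. This contradicts Lemma 6.2 and (3). So for large $\nu$ the scheme cut by $p$ is a section of $X_\nu\to B_\nu$, hence a Cartier divisor. The sequence therefore lifts to the blowup of $p$, and to its normalization.

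By Zariski's theorem [Z], repeatedly blowing up singular points and normalizing resolves a surface in finitely many steps. So we reach a model $Y$, to which the sequence lifts, with $Y_\eta$ smooth. It remains to check minimality.

Let $E\subset Y_\eta$ be an irreducible curve contracted in $\mathbb P^3$. After altering $T$, it is the generic fibre of a subvariety $W\subset Y$ that maps onto a section of $\mathbb P^3\times T\to T$. We claim that $W$ meets the general fibre of $X_\nu$ for large $\nu$.

Suppose not. Then $W$ cuts a finite scheme on infinitely many $X_\nu$, with ideal $\mathfrak b$ and length $n_\nu$. Corollary 5.2 gives $n_\nu/\alpha_\nu\to-E^2/4>0$.

The ideal $\mathcal I_W$ is invertible over a dense open subset of $T$. Hence its first Fitting ideal contains the ideal of the pullback of some effective Cartier divisor $\Delta'\subset T$. The ideal $\mathfrak b$ is a quotient of the pullback of $\mathcal I_W$. Being a local complete intersection of codimension 2, it equals its own first Fitting ideal. So $\mathfrak b$ contains the ideal of $u_\nu^*\Delta'$. Since $V(\mathfrak b)$ embeds in $B_\nu$, we get $n_\nu\le\deg u_\nu^*\Delta'=O(t_\nu)$. This contradicts (3), and proves the claim.

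A curve embedded in $\mathbb P^3$ meets the inverse image of a point of $\mathbb P^3$ in a scheme of length at most one. It cannot, therefore, meet two distinct curves contracted to the same point. So each exceptional fibre of the resolution is a single irreducible curve. This is not a $(-1)$-curve, because it lies over a singular point of the normalized quartic. □

## 7. Proof of Theorem 1.1

Take $Y$ as in Proposition 6.3. Blow it up over a proper closed subset of $T$ to obtain a model $Y_1$ on which the pullback of $\Omega_{Y/T}$, modulo torsion, is a vector bundle $\mathcal G$ of rank 2. Resolve the maps $X_\nu\dashrightarrow Y_1$ by $X'_\nu$.

Since $X_\nu$ is embedded in $Y\times_TB_\nu$, the pullback of $\Omega_{Y/T}$ surjects onto $\omega$. On $X'_\nu$ this surjection factors through $\mathcal G$, because $\omega$ has no torsion. Hence
$$\kappa_\nu=\omega\cdot c_1\mathcal G-c_2\mathcal G\qquad\text{on }X'_\nu. \tag{6}$$

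By Remark 2.4, the anticanonical class of $Y_\eta$ is effective. So $L-c_1\mathcal G$ is effective on $Y_1$ for some ample bundle $L$ on $T$. For large $\nu$, a fixed divisor in this class does not contain the image of $X'_\nu$. As $\omega$ is nef,
$$\omega\cdot c_1\mathcal G\le(2g_\nu-2)\deg u_\nu^*L=O(t_\nu d_\nu).$$
Divide (6) by $\alpha_\nu$ and let $\nu\to\infty$. From $\kappa_\nu\ge0$, (3) and Proposition 5.1 we get
$$e(Y_\eta)=c_2\mathcal G\cdot Y_\eta\le0 .$$

Thus every quartic parametrized by some dense open subset of $T$ has a resolution with $e\le0$, and then its minimal resolution also has $e\le0$. For large $\nu$, the general member of $X_\nu$ lies on such a quartic, and not in its singular locus. Proposition 4.1 gives $d_\nu\le4g_\nu$, a contradiction. □

## 8. Final comments

The reduction to quartics is explicit and holds for $d\ge4g+74$. The limit argument of §§5–7 does not produce a value for $c$.

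The coefficient 4 comes from (2) with $\sigma=5$, and we do not claim that it is optimal. Lowering it by this method would require a treatment of curves on quintic surfaces. There the anticanonical class need not be effective, and (6) no longer bounds the Euler number.

For $d<4g+c$ we obtain only the restrictions (2) and Theorem 1.2. In particular, we do not decide whether there is a non-isotrivial complete family of smooth space curves over $\mathbb C$.

## References

[A] S. Ju. Arakelov, *Families of algebraic curves with fixed degeneracies*, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971).

[B] O. Benoist, *Complete families of smooth space curves and strong semistability*, Math. Nachr. 289 (2016).

[CR1] M.-C. Chang, Z. Ran, *Closed families of smooth space curves*, Duke Math. J. 52 (1985).

[CR2] M.-C. Chang, Z. Ran, *Dimension of families of space curves*, Compositio Math. 90 (1994).

[E] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. École Norm. Sup. 6 (1973).

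[EP] G. Ellingsrud, C. Peskine, *Sur les surfaces lisses de $\mathbb P_4$*, Invent. Math. 95 (1989).

[FP] J. Fernández de Bobadilla, M. Pe Pereira, *The Nash problem for surfaces*, Ann. of Math. 176 (2012).

[GP1] L. Gruson, C. Peskine, *Genre des courbes de l'espace projectif*, in Lecture Notes in Math. 687, Springer, 1978.

[GP2] L. Gruson, C. Peskine, *Section plane d'une courbe gauche: postulation*, in Progr. Math. 24, Birkhäuser, 1982.

[H] J. Harris, *Curves in projective space*, Presses de l'Université de Montréal, 1982.

[L] O. A. Laudal, *A generalized trisecant lemma*, in Lecture Notes in Math. 687, Springer, 1978.

[Z] O. Zariski, *The reduction of the singularities of an algebraic surface*, Ann. of Math. 40 (1939).
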